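\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\ass}[2]{\vskip0.3cm\noindent{\bf #1}. {\sl #2}\vskip0.3cm\noindent}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Cor}{\mathrm{Cor}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\res}{\mathrm{res}}
\newcommand{\mean}{\mathop{\mathrm{mean}}}
\newcommand{\h}{\mathfrak h}
\newcommand{\g}{\mathfrak g}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}

\begin{document}

\title{Prasad's conjecture on Galois periods for the discrete series of arbitrary quasi-split groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Introduction}

\bigskip

Let $F$ be a finite extension of $\mathbb Q_p$, let $E/F$ be a quadratic extension, $\sigma$ its non-trivial automorphism and $\eta$ the associated character of $F^\times$. Fix a quasi-split connected reductive group $H$ over $F$. For an irreducible smooth representation $\pi$ of $H(E)$ and a character $\chi$ of $H(F)$, put
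$$m(\pi,\chi)=\dim\Hom_{H(F)}(\pi,\chi).$$
Prasad [P] attached to these data a quadratic character $\omega_H$ of $H(F)$ and a second quasi-split $F$-form $H^{\op}$ of $H_E$. If $H=GL(n)$, then $H^{\op}$ is a unitary group and $\omega_H=(\eta\circ\det)^{n+1}$. If $H=G_2$, then $H^{\op}=H$ and $\omega_H=1$. The general definitions are in 1.2 and 1.5. Each $\alpha$ in the kernel $\ker^1$ of $H^1(F,H)\to H^1(E,H)$ defines an inner form $H_\alpha$ with $H_\alpha(E)=H(E)$. The number we compute is
$$M(\pi)=\sum_{\alpha\in\ker^1}\dim\Hom_{H_\alpha(F)}(\pi,\omega_{H_\alpha}).$$

We consider the discrete series, that is, the irreducible unitary representations that are square-integrable modulo the centre. According to the local Langlands conjecture, they fall into packets $\Pi(\varphi)$ indexed by the bounded discrete parameters $\varphi$ of $H_E$. Let $S_\varphi$ be the centralizer of $\varphi$ in $\hat H$, and $\bar S_\varphi$ its quotient by its intersection with the centre of $\hat H$. Choose a Whittaker datum of $H(E)$ whose character is trivial on the $F$-points of the maximal unipotent subgroup. The members $\pi(\varphi,\lambda)$ of $\Pi(\varphi)$ are then indexed by the irreducible representations $\lambda$ of $\bar S_\varphi$. This indexing is required to satisfy the character identities of ordinary endoscopy and those of one case of twisted endoscopy, the base change from $H^{\op}(F)$ to $H(E)$. These standard conjectures are listed in 5.1. None of them refers to periods.

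\ass{Theorem}{Assume the conjectures of 5.1. For every bounded discrete parameter $\varphi$ of $H_E$ and every irreducible representation $\lambda$ of $\bar S_\varphi$,
$$M(\pi(\varphi,\lambda))=\sum_{\tilde\varphi}\dim\lambda^{S_{\tilde\varphi}},$$
where $\tilde\varphi$ runs over the equivalence classes of parameters of $H^{\op}$ that extend $\varphi$.}

For semisimple $H$ this is the formula of [P], Conjecture 2, for discrete parameters; the degree and the cokernel that occur there are trivial in this case. For any $H$, summing with the weights $\dim\lambda$ gives the stable form of the conjecture ([B1], Conjecture 1, with $\chi=\omega_H$). There is no restriction on the type of $H$, on $p$ or on ramification.

The theorem is conditional, as any statement about these packets must be at present. Sections 1 to 4 use none of the conjectures. For $G_2$ they can be removed altogether, thanks to the work of Gan--Savin [GS] and Takanashi [T].

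\ass{Corollary}{The formula of the theorem holds for $H=G_2$ and the packets of Gan and Savin, for every $p$ and every $E/F$.}

The conjecture was known for the discrete series of $GL(n)$ ([Kab], [AR]), of the unitary groups split by $E$ ([FLO]), of $SL(n)$ ([AP]) and of some groups of small rank (see [Lu]). Beuzart-Plessis [B1] proved an integral formula for $m(\pi,\chi)$ and settled the case of the Steinberg representation for every $H$. For symplectic and special orthogonal groups, Beuzart-Plessis and Wan [BW] obtained a necessary condition for distinction, and the sum of the multiplicities over certain packets. Wang [Wa] has partial results for regular supercuspidal representations. Over finite fields the analogous problem was solved by Kawanaka [Kaw] and Lusztig [Lus]. We use results of [BW] and, for the corollary, of [T]. Both are cited as preprints, and [T] rests on the stabilization of the twisted trace formula.

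The method is the one Waldspurger introduced for the Gross--Prasad conjecture [W]. One inserts the endoscopic character identities in an integral formula for the multiplicity, identifies the resulting stable terms by means of a second integral formula on a twisted space, and removes the last ambiguity by integrality and the generic member of the packet. Here the first step produces a sum over the $F$-forms of an endoscopic group of $H_E$. It rests on the fact that, on $F$-points, the transfer factor is a product of two of Prasad's characters (3.2). The part played in [W] by $\varepsilon$-factors is played by the sign of a conjugate self-dual representation, an analogue of the twisted Frobenius--Schur indicator used in [Kaw]. These two formulas determine everything up to a possible twist of $\omega_H$ by a quadratic character. For $GL(n)$, this is the question whether a conjugate self-dual representation is distinguished or $\eta$-distinguished. We settle it in Section 4 by comparing $L^2(H(F)\backslash H(E),\omega_H)$ with a twisted orbital integral. For $GL(n)$, comparisons of this kind are due to Gow [Go] over finite fields and to Beuzart-Plessis [B2] over local fields. Ours uses test functions in the style of Rodier [R], viewed microlocally as in [NV].

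\section{Parameters and tori}

\subsection{Notation}

Write $\Gamma\supset\Gamma_E$ for the absolute Galois groups and $W_F\supset W_E$ for the Weil groups. Put $L_E=W_E\times SL(2,\mathbb C)$. For $w$ in $\Gamma$ or $W_F$, put $[w]=0$ if $w$ fixes $E$ and $[w]=1$ otherwise. Fix $j\in W_F\setminus W_E$. Fix a non-trivial character $\psi$ of $F$ and $\delta\in E^\times$ with $\sigma(\delta)=-\delta$. Put $\psi_E(a+\delta b)=\psi(b)$ for $a,b\in F$.

Put $G=H(E)$. A virtual discrete series $\Sigma$ is a finite linear combination of discrete series. All functions of a representation are extended by linearity. We write $\Theta_\Sigma$ for the character and $\Phi_\Sigma(g)=|D(g)|_E^{1/2}\Theta_\Sigma(g)$, where $D(g)$ is the Weyl discriminant. The function $\Phi_\Sigma$ is locally bounded.

We call $H$ \emph{acyclic} if its derived group is simply connected and $H^1(F,H)=H^1(E,H)=1$. Every $H$ has an acyclic central extension by an induced torus: take a coflasque resolution ([CT], \S4) and use Tate--Nakayama duality.

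\subsection{Extensions of a parameter}

The $L$-group ${}^LH^{\op}=\hat H\rtimes W_F$ is obtained by composing the action of each $w\notin W_E$ on $\hat H$ with the pinned Chevalley involution. It contains ${}^LH_E$ with index $2$.

Let $Z$ be the centre of $\hat H$, with the Galois action coming from $H$. Put $Z_F=Z^\Gamma$ and $Z_E=Z^{\Gamma_E}$. Define $\Cor:Z_E\to Z_F$ by $\Cor(z)=z\sigma(z)$, and let $Z_{\op}$ be its kernel. An element of ${}^LH^{\op}$ outside ${}^LH_E$ acts on $Z_E$ by $z\mapsto\sigma(z)^{-1}$. For $u\in Z_{\op}$, the map $c_u(w)=u^{[w]}$ is a cocycle of $W_F$ in $Z$. It defines a character $\chi_u$ of $H(F)$, which depends only on the class of $u$ in
$$\cA=Z_{\op}/\{z\sigma(z)^{-1};\ z\in Z_E\}.$$
This finite group is killed by $2$.

Let $\varphi:L_E\to{}^LH_E$ be a discrete parameter. All our parameters are bounded. The group $\bar S_\varphi=S_\varphi/Z_E$ is finite. Put
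$$\cY=\{y\in\hat H\rtimes j\subset{}^LH^{\op};\ y\varphi(w)y^{-1}=\varphi(jwj^{-1})\text{ for all }w\in L_E\}.$$
This set is empty or a torsor under $S_\varphi$. For $y\in\cY$, the element $q(y)=y^2\varphi(j^2)^{-1}$ lies in $S_\varphi$ and commutes with $y$. For $z\in Z_E$ we have
$$q(zy)=z\sigma(z)^{-1}q(y),\qquad zyz^{-1}=\Cor(z)y.$$
For $u\in Z_{\op}$, put $\cX_u=q^{-1}(u)$ and $n(\varphi,u)=|Z_F\backslash\cX_u|$. This is the number of cosets $Z_Ey$ that meet $\cX_u$, and it depends only on the class of $u$ in $\cA$. If $q(y)$ lies in $Z_E$, it lies in $Z_{\op}$, because it commutes with $y$. Hence:

\smallskip
(1) $\sum_{u\in\cA}n(\varphi,u)\le|\bar S_\varphi|$, with equality if and only if $\cY\ne\emptyset$ and $q(\cY)\subset Z_E$.
\smallskip

The map $\tilde\varphi\mapsto\tilde\varphi(j)$ identifies the extensions of $\varphi$ with $\cX_1$, and their equivalence classes with the orbits of $S_\varphi$. The group $\bar S_\varphi$ acts by conjugation on the finite set $\bar\cX=\Cor(Z_E)\backslash\cX_1$. The stabilizer of the class of $\tilde\varphi$ is the image of $S_{\tilde\varphi}$. By Frobenius reciprocity:

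\smallskip
(2) the right side of the theorem is the multiplicity of $\lambda$ in the permutation representation $\mathbb C[\bar\cX]$.

\subsection{Two reductions}

\ass{Lemma}{(i) Let $H_1\to H$ be a central extension by an induced torus $C$. Then $n(\varphi,u)$ is unchanged when $\varphi$ is regarded as a parameter of $H_{1,E}$.

(ii) Suppose that $H_{\rm der}$ is simply connected, and put $\mathbf D=H/H_{\rm der}$. Let $b:W_E\to Z$ be the parameter of a unitary character of $\mathbf D(E)$ that extends $\chi_u$. Then $n(\varphi,u)=n(b\varphi,1)$.}

Proof. (i) An element of the set $\cX_u$ for $H_1$ maps to some $c\rtimes j\in{}^LC^{\op}$. The defining equations give $c\in\hat C^\Gamma$. This group is connected, so $c$ lifts to $Z(\hat H_1)^\Gamma$. Multiplying by the inverse of a lift brings our element into ${}^LH^{\op}$. This proves that the natural map between the two quotients is surjective. It is injective because $Z(\hat H_1)^\Gamma\cap\hat H=Z_F$.

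(ii) Restriction of characters corresponds to corestriction of cocycles, which is given by
$$(1)\qquad \Cor(b)(w)=b(w)\,j(b(j^{-1}wj))\quad(w\in W_E),\qquad\Cor(b)(j)=b(j^2).$$
So there is $z\in Z$ with $\Cor(b)(w)c_u(w)=z\,w(z)^{-1}$ for all $w\in W_F$. The equations for $w\in W_E$ say that $y\mapsto zy$ maps the set $\cY$ of $\varphi$ onto that of $b\varphi$. The equation for $j$ says that this map multiplies $q$ by $u$. Finally, $u^{-1}=u$ in $\cA$. $\square$

\smallskip
If $H$ is a torus, (1) shows in the same way that $n(\varphi,u)=1$ when the character attached to $\varphi$ restricts to $\chi_u$, and that $n(\varphi,u)=0$ otherwise.

\subsection{Tori}

Fix a Galois-stable pinned maximal torus $\hat T$ of $\hat H$. Let $W$ be the Weyl group and $R$ the set of roots of $H$. A \emph{type} of $H$ is a continuous action $\nu$ of $\Gamma$ on $X^*(\hat T)$ such that each $\nu(w)$ differs from the pinned action of $w$ by an element of $W$. It defines an $F$-torus $T_\nu$ dual to $\hat T$. Since $H$ is quasi-split, there is an admissible embedding of $T_\nu$ in $H$ over $F$, and we fix one. The formula $\nu^{\op}(w)=(-1)^{[w]}\nu(w)$ gives a bijection from the types of $H$ to those of $H^{\op}$.

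Let $x\in T_\nu(F)$ be strongly regular. The rational classes that are stably conjugate to $x$, in the various pure inner forms of $H$, are indexed by $z\in H^1(F,T_\nu)$. We denote them by $x_z$. Each class comes from exactly $|W|$ triples $(\nu,x,z)$, which $W$ permutes simply transitively. If $z$ maps into $\ker^1$, then $x_z$ defines a class in $G$, whose invariant relative to $x$ is $\res(z)\in H^1(E,T_\nu)$.

Let $A_H$ be the split centre of $H$. Call $\nu$ elliptic if $T_\nu/A_H$ is anisotropic over $F$; it need not be so over $E$. For such $\nu$, the group $H^1(F,T_\nu)$ is dual to $\hat T^{\nu(\Gamma)}/Z_F^0$. It maps onto $H^1(F,H)$, which is dual to $Z_F/Z_F^0$, and restriction to $E$ is dual to $\Cor$ (see [K2], \S1).

We shall integrate bounded functions on $T_\nu(F)$ that are finite sums of eigenfunctions for $A_H(F)$. The \emph{mean} of such a function is the integral of its $A_H(F)$-invariant part over $T_\nu(F)/A_H(F)$, for the Haar measure of mass $1$.

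\subsection{Prasad's character}

Let $\rho$ be the half-sum of the positive roots. For $x\in H(F)$, let $\tilde x\in H_{\rm sc}(\bar F)$ have the same image as $x$ in the adjoint group. Then $w\mapsto\rho(w(\tilde x)\tilde x^{-1})$ is an element of $H^1(F,\{\pm1\})=F^\times/F^{\times2}$, and $\omega_H(x)$ is its image under $\eta$ ([P], \S8). The same definition applies to inner forms. The next formula is close to the descriptions of $\omega_H$ on tori in [Wa].

\ass{Lemma}{Let $(a_\beta)_{\beta\in R}$ be $a$-data for $T_\nu$ over $F$. For regular $x\in T_\nu(F)$,
$$\omega_H(x)=\eta\Big(\prod_{\beta\in R}\frac{\beta(x)-1}{a_\beta}\Big).$$}

Proof. Since $a_{-\beta}=-a_\beta$, the product is the square of $P=\rho(\tilde x)^{-1}\prod_{\beta>0}(\beta(x)-1)/a_\beta$. The element $P$ does not depend on the choice of positive roots. It follows that $w(P)/P=\rho(w(\tilde x)\tilde x^{-1})$ for $w\in\Gamma$. $\square$

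\smallskip
In particular, Prasad's characters take the same value at all the $x_z$.

Suppose that $H$ is acyclic, and let $d:H\to\mathbf D$ be the projection. By the Langlands correspondence for tori, $u\mapsto\chi_u$ identifies $\cA$ with the dual of $\mathbf D(F)/\Nm\,\mathbf D(E)$. Moreover:

\smallskip
(1) $\omega_H$ is one of the $\chi_u$.
\smallskip

Indeed, it factors through $\mathbf D(F)$. If $T_0$ is a maximal torus of a Borel subgroup over $F$, then $d(T_0(E))=\mathbf D(E)$. For $x\in\Nm\,T_0(E)$, the class in $F^\times/F^{\times2}$ that defines $\omega_H(x)$ is a corestriction from $E$, so $\eta$ is trivial on it.

\section{Two integral formulas}

\subsection{The multiplicity}

Let $\pi$ be a discrete series of $G$ and $\chi$ a unitary character of $H(F)$. Theorem 3 of [B1] states that $m(\pi,\chi)$ is the integral of $D^H\Theta_\pi\chi^{-1}$ over the elliptic classes of $H(F)/A_H(F)$, provided $\chi$ agrees with the central character of $\pi$ on $A_H(F)$. On $H(F)$ we have $D^H\Theta_\pi=\Phi_\pi$. For $\chi=\omega_H\chi_u$ the formula therefore reads
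$$(1)\qquad m(\Sigma,\chi)=|W|^{-1}\sum_{\nu\ \rm elliptic}\ \mean_{x\in T_\nu(F)}\ \chi(x)\sum_z\Phi_\Sigma(x_z),$$
where $z$ runs over the kernel of $H^1(F,T_\nu)\to H^1(F,H)$. With our definition of the mean, no condition on central characters is needed. If $\Sigma$ is stable, the inner sum equals $|H^1(F,T_\nu)|\,|H^1(F,H)|^{-1}\Phi_\Sigma(x)$.

The theorem of [B1] applies to each $H_\alpha$ as well. Hence:

\smallskip
(2) $M(\Sigma)$ is given by (1), with $\chi=\omega_H$ and with $z$ running over the kernel $K_\nu$ of $H^1(F,T_\nu)\to H^1(E,H)$.

\subsection{Twisted conjugacy classes}

In 2.2 and 2.3, $H$ is acyclic. The $\sigma$-class of $g\in G$ is the set of elements $g_1g\sigma(g_1)^{-1}$ with $g_1\in G$. Let $\nu$ be elliptic, put $T=T_\nu$, and let $x\in T(F)$ be strongly regular. Denote by $\mathcal N(x)$ the set of $\sigma$-classes of elements $g$ such that $g\sigma(g)$ is stably conjugate to $x$. For such $g$, let ${\rm inv}(g)\in H^1(E,T)$ be the invariant of $g\sigma(g)$ relative to $x$.

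\ass{Lemma}{(i) The set $\mathcal N(x)$ is non-empty if and only if $d(x)\in\Nm\,\mathbf D(E)$. It is then a torsor under $H^1(F,T)$, and translation by $z$ multiplies ${\rm inv}(g)$ by $\res(z)$.

(ii) Let $s\in\hat T$ be fixed by $\nu^{\op}(\Gamma)$, and let $\chi_s$ be the character of $T(F)$ defined by $c_s$. Then $\langle{\rm inv}(g),s\rangle=\chi_s(x)$ for all $g\in\mathcal N(x)$.}

Proof. Choose $h\in H(\bar F)$ with $g\sigma(g)=hxh^{-1}$, and put $\zeta(w)=h^{-1}g^{[w]}w(h)$ for $w\in\Gamma$. Since $\sigma(g\sigma(g))=g^{-1}(g\sigma(g))g$, the element $\zeta(w)$ commutes with $x$, so it lies in $T$. We have
$$(1)\qquad\zeta(w)\,w(\zeta(w'))\,\zeta(ww')^{-1}=x^{[w][w']},$$
and the restriction of $\zeta$ to $\Gamma_E$ represents ${\rm inv}(g)$.

Conversely, let $\zeta$ be a cochain satisfying (1). Since $H^1(E,H)=1$, there is $h$ with $\zeta(w)=h^{-1}w(h)$ on $\Gamma_E$. Then (1) shows that $g=h\zeta(j)j(h)^{-1}$ lies in $G$ and that $g\sigma(g)=hxh^{-1}$. Thus $\mathcal N(x)$ is the set of solutions of (1) modulo coboundaries.

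It is non-empty exactly when the class of $x^{[w][w']}$ in $H^2(F,T)$ vanishes. The torus $T\cap H_{\rm der}$ is anisotropic, so its $H^2$ is zero and $H^2(F,T)$ injects into $H^2(F,\mathbf D)$. Since $H^1(E,\mathbf D)=0$, the group $\mathbf D(F)/\Nm\,\mathbf D(E)=H^2(E/F,\mathbf D(E))$ also injects into $H^2(F,\mathbf D)$. This proves (i).

Let $T^{\op}$ be the torus of type $\nu^{\op}$. The corestriction of $\zeta|_{\Gamma_E}$ to $H^1(F,T^{\op})$ takes the value $\zeta(w)\,j(\zeta(j^{-1}wj))^{-1}$ at $w\in\Gamma_E$, and the value $\zeta(j^2)$ at $j$. By (1), these values are $\zeta(j)\,w(\zeta(j))^{-1}$ and $\zeta(j)\,j(\zeta(j))\,x^{-1}$. The corestriction is therefore the class of $w\mapsto x^{-[w]}$. This class is the image of $x$ under the connecting map of
$$1\to T^{\op}\to{\rm Res}_{E/F}T\to T\to1.$$
The connecting map of the dual sequence sends $s$ to the class of $c_s$. The two connecting maps are adjoint for the Tate--Nakayama and Langlands pairings ([KS], Appendix A.3). All these classes are killed by $2$, so sign conventions do not matter, and (ii) follows. $\square$

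\subsection{The sign of a discrete series}

Let $\pi$ be a discrete series of $G$. The bilinear forms $B$ on its space such that $B(\pi(g)v,\pi(\sigma g)v')=B(v,v')$ for all $g$ form a space of dimension at most $1$, which is stable under transposition. Let $c(\pi)$ be the trace of transposition on it. Thus $c(\pi)=\pm1$ if $\pi^\sigma\simeq\pi^\vee$, and $c(\pi)=0$ otherwise.

\ass{Proposition}{For every virtual discrete series $\Sigma$,
$$(1)\qquad c(\Sigma)=|\cA|\,|W|^{-1}\sum_{\nu\ \rm elliptic}\ \mean_{x\in T_\nu(F)}\sum_{g\in\mathcal N(x)}\Phi_\Sigma(g\sigma(g)).$$
If $\Sigma$ is stable, then $c(\Sigma)=\sum_{u\in\cA}m(\Sigma,\omega_H\chi_u)$.}

Proof. We use the multiplicity formula of [BW] in its twisted form, which is the following statement. Let $(\tilde{\mathbf G},\tilde{\mathbf H})$ be a twisted symmetric pair that is tempered and coregular. Coregular means that $\tilde{\mathbf H}$ contains regular elements of $\tilde{\mathbf G}$ and that $(D^{\tilde{\mathbf H}})^2/D^{\tilde{\mathbf G}}$ is locally bounded on $\tilde{\mathbf H}$. Let $\tilde\Pi$ be an extension to $\tilde{\mathbf G}$ of a discrete series $\Pi$ of $\mathbf G$, with central character trivial on $A_{\mathbf G}\cap\mathbf H$. Then the trace of $\tilde{\mathbf H}$ on $\Hom_{\mathbf H}(\Pi,\mathbb C)$ is the integral of $D^{\tilde{\mathbf H}}\Theta_{\tilde\Pi}$ over the elliptic classes of $\tilde{\mathbf H}$ modulo the split centre, for the measure of the Weyl integration formula. We need this only up to a positive constant independent of $\Pi$.

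Take $\mathbf G=G\times G$, twisted by the exchange of the factors. Take $\mathbf H=\{(g,\sigma g)\}$, the fixed group of the involution $(g,g')\mapsto(\sigma g',\sigma g)$, which commutes with the exchange. The untwisted pair is the group case, so it is tempered. The twisted space $\tilde{\mathbf H}$ is $G\rtimes\sigma$. If $g\sigma(g)$ is stably conjugate to $x\in H(F)$, the discriminants $D^{\tilde{\mathbf H}}$ and $D^{\tilde{\mathbf G}}$ at $g\rtimes\sigma$ are constant multiples of $D^H(x)$ and $D^H(x)^2$. So the pair is coregular.

Take $\Pi=\pi\boxtimes\pi$, extended by the exchange. The trace in question is $c(\pi)$, and the twisted character at $g\rtimes\sigma$ is $\Theta_\pi(g\sigma(g))$. The twisted centralizer of $g\in\mathcal N(x)$ is $T_\nu$. Translating $g$ by an element of this torus multiplies $x$ by its square, and the Jacobian of squaring depends only on the rank. We obtain (1), with $|\cA|$ replaced by some constant $c_H>0$. If the condition on the central character fails, both sides vanish, the right side by translation of $g$ by the centre.

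By Lemma 2.2(i) and 1.5(1),
$$(2)\qquad|\mathcal N(x)|=|H^1(F,T_\nu)|\,|\cA|^{-1}\sum_{u\in\cA}\omega_H(x)\chi_u(x).$$
For stable $\Sigma$, comparison with 2.1(1) gives $c(\Sigma)=c_H|\cA|^{-1}\sum_um(\Sigma,\omega_H\chi_u)$. The Steinberg representation is stable and has sign $\pm1$. For it the last sum is $1$, by Theorem 2 of [B1]. Hence $c_H=|\cA|$. $\square$

\section{Endoscopy over $E$ and its forms over $F$}

\subsection{Forms of an endoscopic datum}

The group $H$ is again arbitrary. Consider an elliptic endoscopic datum $(G',\cG',s)$ of $H_E$. Here $s\in\hat T$, the group $\hat G'$ is the connected centralizer of $s$, and $\cG'\subset{}^LH_E$ is an extension of $W_E$ by $\hat G'$ that centralizes $s$. Write $W'$ and $R'$ for the Weyl group and the roots of $G'$.

A \emph{form} of the datum is a subgroup $\cE\subset{}^LH^{\op}$ that maps onto $W_F$, meets ${}^LH_E$ in $\cG'$, and centralizes some element $s_\cE\in sZ_E$. This element is unique modulo $Z_{\op}$. The outer action of $\cE$ on $\hat G'$ defines a quasi-split $F$-form of $G'$, which we write as $H'^{\op}$. This defines $H'=H'_\cE$. The triple $(H'^{\op},\cE,s_\cE)$ is an endoscopic datum of $H^{\op}$. We put primes on the objects of 1.2 attached to $H'$. Then $s_\cE\in Z'_{\op}$, and $(Z'_F)^0=Z_F^0$ by ellipticity.

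Consider two conditions on a type $\nu$ of $H$:

\smallskip
(1) for each $w\in W_E$, $\nu(w)$ is induced by an element of $\cG'$ above $w$ that normalizes $\hat T$;

(2) $s\cdot\nu(j)(s)\in\Cor(Z_E)$.
\smallskip

Let $\mathcal T_\nu$ be the group of elements of ${}^LH^{\op}$ that normalize $\hat T$ and act on it through $\nu^{\op}$. Given (1), condition (2) says that $\mathcal T_\nu$ centralizes an element of $sZ_E$. In that case $\hat G'\mathcal T_\nu$ is a form. Conversely, for a form $\cE$, the actions $\nu$ with $\mathcal T_\nu\subset\cE$ are exactly the types of $H'_\cE$. Therefore:

\smallskip
(3) the set of elliptic types of $H$ that satisfy (1) and (2) is the disjoint union, over the forms $\cE$, of the sets of elliptic types of $H'_\cE$.
\smallskip

If $H_{\rm der}$ is simply connected, there is an $L$-isomorphism $\xi_\cE:{}^LH'^{\op}\to\cE$ ([L], Proposition 1). We fix one that preserves boundedness. In general, we fix an acyclic extension $H_1$ of $H$ by an induced torus $C$, and do the same for $Z(\hat H_1)\cE$. Then $H'$ is replaced by a central extension $H'_1$ by $C$, and the endoscopic characters and transfer factors live on $H'_1(E)$. We leave this out of the notation. This is harmless: the functions whose means we take are invariant under $C(F)$, and the rational classes in a stable class are the same for $H'_1$ and $H'$. Cohomology groups always refer to $H$, $H'$ and their own tori.

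\subsection{The transfer factor on $F$-points}

A Whittaker datum as in the introduction comes from an $F$-pinning of $H$ and the character $\psi_E$. Let $\Delta$ be the transfer factor over $E$ normalized by this datum, without the term $\Delta_{IV}$ ([LS]; [KS], 5.3).

\ass{Proposition}{Let $\cE$ be a form and $\nu$ a type of $H'$. Compute $\Delta$ with the restriction of $\xi_\cE$ to ${}^LG'$. Let $x\in T_\nu(F)$ be strongly regular, and regard it as an element of $H'(F)$ and of $H(F)$. Then
$$\Delta(x,x)=\omega_H(x)\,\omega_{H'}(x).$$}

Proof. We may take $s=s_\cE$. Compute the factor with the given embeddings of $T_\nu$. Then $\Delta_{III_1}=1$, and four terms remain: $\varepsilon$, $\Delta_I$, $\Delta_{II}$ and $\Delta_{III_2}$. Each will turn out to be $\pm1$, so the conventions on their exponents play no part.

Choose $a$-data for $T_\nu$ over $F$. Choose $\chi$-data over $F$ for the torus $T_\nu^{\op}$, and compose them with the norm maps to obtain $\chi$-data over $E$. The $L$-embedding of a torus attached to these new $\chi$-data is, up to conjugation by $\hat T$, the restriction of the $L$-embedding attached to the original ones. This is the base change theorem for $\chi$-data in [Sc]. It is a formal computation with cochains, in which the residue characteristic does not intervene.

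The term $\varepsilon$ is $\varepsilon(1/2,V|_{\Gamma_E},\psi_E)$, where $V$ is a difference of two real representations of $\Gamma$. Their restrictions to $\Gamma_E$ are conjugate-orthogonal, and $\psi_E$ is trivial on $F$. So $\varepsilon=1$ by [GGP], Proposition 5.2.

The splitting invariant over $E$ is the restriction of the splitting invariant $\ell$ over $F$. Hence $\Delta_I=\langle\res\,\ell,s\rangle=\langle\ell,s\cdot\nu(j)(s)\rangle=1$.

By our choice of $\chi$-data, the cocycle that defines $\Delta_{III_2}$ is the restriction to $W_E$ of a parameter of $T_\nu^{\op}$. The corresponding character of $T_\nu(E)$ factors through the norm $x\mapsto x\sigma(x)^{-1}$ to $T_\nu^{\op}(F)$. So $\Delta_{III_2}=1$ on $T_\nu(F)$.

It remains to compute $\Delta_{II}$. Consider the $\Gamma$-orbit of a pair $\{\pm\beta\}\subset R\setminus R'$, and let $k$ be the field of definition of the pair. Let $K$ and $K'$ be the quadratic \'etale $k$-algebras defined by the actions $\nu$ and $\nu^{\op}$ on $\{\pm\beta\}$. Then $K\otimes_FE=K'\otimes_FE$, and the factors of this algebra correspond to the $\Gamma_E$-orbits of roots concerned. The associated quadratic characters of $k^\times$ satisfy
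$${\rm sgn}_{K'/k}={\rm sgn}_{K/k}\cdot(\eta\circ\Nm_{k/F}).$$
The $\chi$-data over $F$ give a character $\chi'$ of $K'^\times$ that extends ${\rm sgn}_{K'/k}$. The numbers $(\beta(x)^{\pm1}-1)/a_{\pm\beta}$ define an element $y\in K^\times$. The norm from $K\otimes_FE$ to $K'$ restricts to $\Nm_{K/k}$ on $K$. So the contribution of our orbit to $\Delta_{II}$ is
$$\chi'(\Nm_{K/k}\,y)={\rm sgn}_{K'/k}(\Nm_{K/k}\,y)=\eta(\Nm_{K/F}\,y).$$
Hence $\Delta_{II}=\eta\big(\prod_{\beta\in R\setminus R'}(\beta(x)-1)/a_\beta\big)$. Apply Lemma 1.5 to $H$ and to $H'$. $\square$

\subsection{Transfer of multiplicities and of signs}

Let $\Sigma$ be a virtual discrete series of $G$ that is the transfer of a stable virtual discrete series $\Sigma'$ of $G'(E)$. A change of the $L$-isomorphism ${}^LG'\simeq\cG'$ twists $\Delta$ and $\Sigma'$ by inverse characters. Write $\Sigma'_\cE$ for the twist that goes with $\xi_\cE$. Put $r=|\Cor(Z_E)/Z_F^0|$.

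\ass{Proposition}{(i) We have
$$M(\Sigma)=r^{-1}\sum_\cE|H^1(F,H'_\cE)|\ m(\Sigma'_\cE,\omega_{H'_\cE}).$$
(ii) If $H$ is acyclic, then
$$c(\Sigma)=\sum_\cE|H^1(F,H'_\cE)|\sum_{u\in\cA}m(\Sigma'_\cE,\omega_{H'_\cE}\chi_{s_\cE u}).$$}

Proof. For strongly regular $g$, the value $\Phi_\Sigma(g)$ is the sum of $\Delta(x,g)\Phi_{\Sigma'}(x)$ over the stable classes $x$ of $G'(E)$ that correspond to $g$. Suppose that $g$ is stably conjugate to an element of $H(F)$. Among the $|W|$ pairs $(\nu,x)$ that represent its stable class, consider those that satisfy 3.1(1). The classes of $G'(E)$ in question are the orbits of $W'$ on these pairs, and $W'$ acts freely. Insert this in 2.1(2). We obtain
$$M(\Sigma)=|W'|^{-1}\sum_\nu\mean_{x\in T_\nu(F)}\omega_H(x)\Phi_{\Sigma'}(x)\sum_{z\in K_\nu}\Delta(x,x_z),$$
where $\nu$ runs over the elliptic types that satisfy 3.1(1).

We have $\Delta(x,x_z)=\Delta(x,x)\langle z,s\cdot\nu(j)(s)\rangle^{\pm1}$. By 1.4, the annihilator of $K_\nu$ is $\Cor(Z_E)/Z_F^0$. So the sum over $z$ vanishes unless 3.1(2) holds, in which case it equals $r^{-1}|H^1(F,T_\nu)|\Delta(x,x)$. By 3.1(3) and Proposition 3.2,
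$$M(\Sigma)=r^{-1}\sum_\cE|W'|^{-1}\sum_\nu|H^1(F,T_\nu)|\mean_{x\in T_\nu(F)}\omega_{H'}(x)\Phi_{\Sigma'_\cE}(x),$$
where $\nu$ now runs over the elliptic types of $H'_\cE$. Comparison with 2.1(1) for the stable character $\Sigma'_\cE$ gives (i).

For (ii), start from 2.3(1). The sum over $z$ is replaced by
$$|\cA|\,\Delta(x,x)\sum_{g\in\mathcal N(x)}\langle{\rm inv}(g),s\rangle^{\pm1},$$
and the factor $\omega_H(x)$ is absent. Here $K_\nu=H^1(F,T_\nu)$, so Lemma 2.2(i) shows that this sum again vanishes unless 3.1(2) holds. In that case we may replace $s$ by $s_\cE$, because $Z_E$ is connected. By Lemma 2.2(ii), 2.3(2) and Proposition 3.2, the expression equals
$$|H^1(F,T_\nu)|\ \omega_{H'}(x)\sum_{u\in\cA}\chi_{s_\cE u}(x).$$
We conclude as before. $\square$

\section{A twisted orbital integral}

\subsection{The space $X$}

Fix an $F$-pinning $(B_0,T_0,\{X_\beta\})$ of $H$, and let $w_0$ be the longest element of $W$. Let $\iota$ be the involution of $H$ that acts on $T_0$ by $x\mapsto w_0(x)^{-1}$ and sends $X_\beta$ to $-X_{-w_0\beta}$. Put
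$$\tau(g)=\iota(g)^{-1},\qquad\theta=\iota\sigma,\qquad g^*=\tau\sigma(g).$$
The fixed group of $\theta$ in $G$ is $H^{\op}(F)$. The group $G$ acts on $X=\{x\in G;\ x^*=x\}$ by $x\mapsto gxg^*$, with finitely many orbits. The stabilizer $G_x$ is the group of $F$-points of an inner form of $H^{\op}$. Let $\kappa(x)$ be its Kottwitz sign [K1].

Let $\h$ be the Lie algebra of $H(F)$, and $\g=\h\oplus\delta\h$ that of $G$. Fix a non-degenerate symmetric form $(\ ,\ )$ on $\h$, invariant under $H$ and $\iota$, and extend it $E$-bilinearly. For $x\in X$, put
$$\g^x=\{U\in\g;\ \Ad(x^{-1})U^*=U\}.$$
This is an $F$-form of $\g$ on which $(\ ,\ )$ takes values in $F$. It is therefore its own annihilator for $\psi_E((\ ,\ ))$. The Lie algebra of $G_x$ is $\delta\Ad(x)\g^x$. The self-dual measures on these Lie algebras give compatible measures on the groups $G_x$, and hence an invariant measure on $X$. The distribution
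$$I(f)=\int_Xf(x)\kappa(x)\,dx$$
is the stable $\theta$-twisted orbital integral at the identity.

We use $\exp$ on a small $\Ad(G)$-invariant neighbourhood of $0$, on which it is injective. There, $x\exp(U)$ lies in $X$ if and only if $U\in\g^x$. It is then the transform of $x$ by $\exp(\Ad(x)U/2)$. In the coordinate $U$, the measure on $X$ is the self-dual measure of $\g^x$, up to a constant independent of $x$.

Put $N^+=\sum X_\beta$, and let $N$ be the opposite nilpotent element of the principal $\mathfrak{sl}_2$-triple. Let $\cS=N+\g^{N^+}$ be Kostant's slice, where $\g^{N^+}$ is the centralizer. Two conjugate elements of $\cS$ are equal. The map $\tau$ fixes $N$ and $N^+$ and preserves every geometric semisimple class, so it fixes $\cS$ pointwise. If $Y\in\cS$ is semisimple, its centralizer is a torus on which $\tau$ acts as an element of the Weyl group fixing $Y$. Hence:

\smallskip
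(1) $\tau$ is the identity on the centralizer of a semisimple element of $\cS$.
\smallskip

We also have:

\smallskip
(2) if $z\in H(F)$ centralizes a semisimple element of $\cS\cap\h$, then $z\in X$ and $\kappa(z)=\omega_H(z)$.
\smallskip

The first assertion follows from (1). The group $G_z$ is the twist of $H^{\op}$ by the cocycle $w\mapsto z^{[w]}$. Its sign is obtained by applying $\rho$ to the coboundary of $w\mapsto\tilde z^{[w]}$, with $\tilde z$ as in 1.5. Since $\iota(\tilde z)=\tilde z^{-1}$, this gives the cocycle $(w,w')\mapsto\rho(w(\tilde z)\tilde z^{-1})^{[w']}$. It is the cup product of $\eta$ with the class that defines $\omega_H(z)$, which proves (2).

\subsection{Test functions}

From now on $t\in F^\times$ is a parameter, and all assertions are made for $|t|$ small enough. An element of $\g$ is \emph{bounded} if it stays in a compact set independent of $t$. An element of $G$ is \emph{small} if it equals $\exp(tU)$ with $U$ bounded. An element of $\g$ is \emph{close to $N$} if it equals $N+tU$ with $U$ bounded. The slice is transverse to the orbit of $N$, so the inverse function theorem gives:

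\smallskip
(1) an element close to $N$ equals $\Ad(k)Y$, with $k$ small and $Y\in\cS$ close to $N$; if it lies in $\h$, one can take $k\in H(F)$ and $Y\in\h$.
\smallskip

Let $\mathcal R$ be the representation of $G$ on $L^2(H(F)\backslash G,\omega_H)$. For $v\in C_c^\infty(\h)$, define a vector $v_t$ of this space, supported on $H(F)\exp(t\delta\,{\rm supp}\,v)$, by
$$v_t(h\exp(t\delta P))=\omega_H(h)\,\psi(t^{-1}(N,P))\,v(P).$$
This is well defined because $g=h\exp(t\delta P)$ satisfies $\sigma(g)^{-1}g=\exp(2t\delta P)$. For the same reason, the formula remains valid whenever $P$ is conjugate to a bounded element. Normalize the invariant measure so that it is $dP$ in these coordinates.

For $Y\in\h$, put $\{P,A\}_Y=(Y,[P,A])$. For bounded $P,A,B\in\h$, the Campbell--Hausdorff formula gives
$$\exp(t\delta P)\exp(t(A+\delta B))=\exp(tA')\exp(t\delta P'),$$
with $A'=A+O(t)$ and $P'=P+B+t[P+B/2,A]+O(t^2)$. Hence
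$$(2)\qquad\mathcal R(\exp t(A+\delta B))\,v_t=\psi(t^{-1}(N,B))\,(v^{A,B})_t,$$
where $v^{A,B}(P)=\psi(\{P+B/2,A\}_N)\,v(P+B)$. For bounded $A$ and $B$, the functions $v^{A,B}$ lie in a finite set independent of $t$. Define the Wigner function
$$\mathcal W_Y(v,v';A,B)=\int_\h\psi(\{C,A\}_Y)\,v(C+B/2)\,\overline{v'(C-B/2)}\,dC.$$
By (2), for bounded $A$ and $B$,
$$(3)\qquad\langle\mathcal R(\exp t(A+\delta B))v_t,v'_t\rangle=\psi(t^{-1}(N,B))\,\mathcal W_N(v,v';A,B).$$

The radical of $\{\ ,\ \}_Y$ is the centralizer $\h^Y$, and $\mathcal W_Y(v,v';\cdot)$ lies in $C_c^\infty(\h/\h^Y\times\h)$. These functions span that space. Indeed, they are obtained from $v\otimes\bar v'$ by a linear change of variables, an integration over $\h^Y$ and a partial Fourier transform.

The space $V=[N^+,\h]$ is a complement to $\h^N$, and hence to $\h^Y$ for $Y$ close to $N$. Fix a lattice $L_2\subset\h^N$, and let $\gamma$ be the characteristic function of $V+L_2$. Given $v$ and $v'$, define $e_t\in C_c^\infty(G)$, supported on small elements, by
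$$e_t(\exp t(A+\delta B))=\gamma(A)\,\psi(t^{-1}(N,B))\,\mathcal W_N(v,v';A,B).$$

\subsection{The comparison}

\ass{Proposition}{There is a constant $c_t>0$ such that, for all $g\in G$,
$$\int_Xe_t(x^{-1}g)\kappa(x)\,dx=c_t\,\langle\mathcal R(g)v_t,\ v'_t\circ\theta\rangle.$$}

Proof. We first prove the following assertion.

\smallskip
(1) If either side is non-zero, then $g=k_1zk_2$, where $k_1$ and $k_2$ are small and $z\in H(F)$ centralizes a semisimple element $Y\in\cS\cap\h$ close to $N$.
\smallskip

Suppose that the right side is non-zero. Note that $v'_t\circ\theta=(v'\circ\tau)_t$. The supports show that $g=k_1hk_2$, with $h\in H(F)$ and $k_1,k_2$ small. By 4.2(2), the right side is a multiple of $\int_\h f_2(\Ad(h^{-1})P)\overline{f_1(P)}\,dP$, where each $f_i$ is the product of $\psi(t^{-1}(N,\cdot))$ and a function from a fixed finite set. By the Plancherel formula on $\h$, there is a lattice $\Omega\subset\h$, independent of $t$, such that $N+t\Omega$ meets $\Ad(h)(N+t\Omega)$. The intersection is open, so it contains a regular semisimple element $Y'$. Apply 4.2(1) to $Y'$ and to $\Ad(h^{-1})Y'$. The two points of $\cS$ obtained are conjugate, hence equal. This gives (1).

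Suppose that the left side is non-zero. Then $g=xk$ with $x\in X$ and $k$ small, and the left side is a multiple of $\int_{\g^x}e_t(\exp(tU)k)\,dU$. As a function of $U\in\g$, the integrand is the product of $\psi_E(t^{-1}(N,U))$ and a compactly supported function invariant under a fixed lattice. Since $\g^x$ is its own annihilator, it meets $N+t\Omega$ for a fixed lattice $\Omega\subset\g$. So it contains a regular semisimple element close to $N$. Write this element as $\Ad(k')Y$ by 4.2(1), and put $z=k'^*xk'\in X$. The condition $\Ad(k')Y\in\g^x$ reads $\Ad(z)Y=Y^*=\sigma(Y)$. Since $Y$ and $\sigma(Y)$ lie in $\cS$, they are equal, and $z$ centralizes $Y$. By 4.1(1) we have $\tau(z)=z$, and therefore $\sigma(z)=z$. This proves (1).

Now let $g=k_1zk_2$ be as in (1). By 4.2(2) we can write
$$\mathcal R(k_2)v_t=(v_2)_t,\qquad\mathcal R(\theta(k_1)^{-1})v'_t=(v_1)_t,$$
where, up to scalars, $v_1$ and $v_2$ lie in a fixed finite set. Put $i=\Ad(z^{-1})\circ\tau=\tau\circ\Ad(z)$. This is an isometric involution of $\h$, and we write $\h_\pm$ for its eigenspaces. It fixes $\h^Y$ pointwise and changes the sign of $\{\ ,\ \}_Y$. So $\h_+/\h^Y$ and $\h_-$ are complementary Lagrangian subspaces of $\h/\h^Y$. In particular, their dimensions do not depend on $z$. Moreover $\g^z=\h_+\oplus\delta\h_-$.

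The scalar product on the right side is $\langle\mathcal R(z)(v_2)_t,(v_1)_t\circ\theta\rangle$. With the change of variable $P=\Ad(z)Q$, it becomes
$$(2)\qquad\omega_H(z)\int_\h\psi(t^{-1}(N,Q-iQ))\,v_2(Q)\,\overline{v_1(iQ)}\,dQ.$$

On the left side, replace $x$ by $k_1xk_1^*$ and then put $x=z\exp(-tU)$. Up to a positive constant independent of $g$, we obtain
$$\kappa(z)\int_{\g^z}e_t(\theta(k_1)\exp(tU)k_2)\,dU.$$
By 4.2(3) and the definition of $e_t$, this equals, up to another such constant,
$$(3)\qquad\kappa(z)\int_{\h_-}\int_{\h_+}\gamma(A+A_0)\,\psi(t^{-1}(N,B))\,\mathcal W_N(v_2,v_1;A,B)\,dA\,dB.$$
Here $A_0\in\h$ is bounded, and $dA\,dB$ is the fixed measure of $\h$.

We may replace $\mathcal W_N$ by $\mathcal W_Y$ in (3). Indeed, on the support of $\mathcal W_Y$ both $B$ and $[A,Y]$ are bounded, and $\gamma$ bounds the component of $A$ in $\h^N$. Since ${\rm ad}\,N$ is injective on $V$, the element $A$ is bounded. The same holds for $\mathcal W_N$. For bounded arguments the two functions agree, because $Y-N=O(t)$.

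Give $\h/\h^Y$ the measure that is self-dual for $\{\ ,\ \}_Y$. This determines a measure on $\h^Y$. The function $\mathcal W_Y$ is invariant under translation of $A$ by $\h^Y$. The integral of $\gamma$ over a coset of $\h^Y$ does not depend on the coset, and it is locally constant in $Y$. So the integration over $\h^Y$ contributes the same positive constant for all $Y$ close to $N$. Fourier inversion on the Lagrangian $\h_+/\h^Y$ then turns (3) into a constant multiple of
$$\kappa(z)\int_{\h_-}\int_{\h_+}\psi(t^{-1}(N,B))\,v_2(C+B/2)\,\overline{v_1(C-B/2)}\,dC\,dB.$$
Put $Q=C+B/2$. Then $iQ=C-B/2$ and $B=Q-iQ$. Since $\kappa(z)=\omega_H(z)$ by 4.1(2), we have found (2), up to a positive constant independent of $g$. $\square$

\subsection{A consequence}

Choose a lattice $L_1\subset V$, and put $L=L_1\oplus L_2$ and $\mathbf L=L+\delta L$. Define $e^0_t$, supported on $\exp(t\mathbf L)$, by $e_t^0(\exp tU)=\psi_E(t^{-1}(N,U))$. Put $f_t(g)=e_t^0(g^{-1})$.

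\ass{Corollary}{(i) The functional $f\mapsto I(f*f_t)$ on $C_c^\infty(G)$ is a finite sum of functionals $f\mapsto\langle\mathcal R(f)u,u'\rangle$, with $u,u'\in L^2(H(F)\backslash G,\omega_H)$.

(ii) There is a $\theta$-invariant Whittaker datum such that, if $\pi$ is irreducible and generic for it, then $\pi(f_t)\ne0$ for $|t|$ small enough.}

Proof. The characteristic function of $(L_1+\h^N)\times L$ is a finite sum of Wigner functions. So $e_t^0$ is a finite sum of functions $e_t$. Since
$$I(f*f_t)=\int_Gf(g)\int_Xe_t^0(x^{-1}g)\kappa(x)\,dx\,dg,$$
Proposition 4.3 gives (i).

The Fourier transform of $f_t\circ\exp$ is a positive multiple of the characteristic function of $\pm t^{-2}(N+t\mathbf L^\perp)$, where $\mathbf L^\perp$ is the dual lattice and the sign depends only on conventions. By 4.2(1), the only nilpotent orbit that meets this set is that of $\pm N$. So $\tr\pi(f_t)$ is a positive multiple of the coefficient of this orbit in the local character expansion of $\pi$. This coefficient is non-zero exactly when $\pi$ is generic for the corresponding datum ([R], [MW], and [V] for $p=2$). The character of that datum is $n\mapsto\psi_E(\pm(N,\log n))$, which is $\theta$-invariant. $\square$

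\section{Proof of the theorem}

\subsection{The conjectures}

We assume the following statements, which are part of the usual formulation of the local Langlands conjecture (see [A], [Kal]). They are needed for $H$ and for the groups obtained from $H$ by repeating two operations: central extension by an induced torus, and passage to a group $H'_\cE$.

\smallskip
{\bf (H1)} The tempered duals of $H(E)$ and $H^{\op}(F)$ are partitioned into packets indexed by bounded parameters, and discrete series correspond to discrete parameters. For each Whittaker datum, the packet $\Pi(\varphi)$ is indexed by the irreducible representations of the component group of $\bar S_\varphi$, and the trivial representation indexes its unique generic member. These data are compatible with parabolic induction, with twisting by characters and with pull-back to central extensions by induced tori. The partition is compatible with $\sigma$ and with contragredients: if $\pi\in\Pi(\varphi)$, then $(\pi^\sigma)^\vee$ has parameter $w\mapsto(1\rtimes j)^{-1}\varphi(jwj^{-1})(1\rtimes j)$, computed in ${}^LH^{\op}$.

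\smallskip
For semisimple $s\in S_\varphi$, put $\Sigma_\varphi^s=\sum_\lambda\tr\lambda(s)\,\pi(\varphi,\lambda)$. Write $\Sigma_\varphi=\Sigma_\varphi^1$.

\smallskip
{\bf (H2)} The character of $\Sigma_\varphi$ is stable. The virtual representation $\Sigma_\varphi^s$ is the transfer of $\Sigma_{\varphi'}$ for the Whittaker-normalized factor. Here the endoscopic datum is given by $s$ and $\cG'=\hat G'\varphi(W_E)$, and $\varphi'$ is $\varphi$ regarded as a parameter of $G'$. The same holds for $H^{\op}$ over $F$.

\smallskip
We include in (H2) a standard consequence ([Sh], \S9). The Plancherel formula of $H^{\op}(F)$ has the form
$$f'(1)=\int\Theta_{\Sigma_{\tilde\varphi}}(f')\,d\mu(\tilde\varphi).$$
The measure $\mu$ is positive. It gives finite non-zero mass to each family of unitary unramified twists of a discrete parameter of a Levi subgroup.

\smallskip
{\bf (H3)} Let $f'\in C_c^\infty(H^{\op}(F))$ be a transfer of $f\in C_c^\infty(G)$ for stable base change with respect to $\theta$. For a bounded parameter $\tilde\varphi$ of $H^{\op}$ with restriction $\varphi$,
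$$\Theta_{\Sigma_{\tilde\varphi}}(f')=\sum_\pi a(\tilde\varphi,\pi)\,\tr(\pi(f)A_\pi).$$
The sum is over the $\theta$-stable members $\pi=\pi(\varphi,\lambda)$ of the packet, $A_\pi$ is an involutive intertwining operator between $\pi$ and $\pi\circ\theta$, and $|a(\tilde\varphi,\pi)|\le\dim\lambda$. If $\pi$ is generic for a $\theta$-invariant Whittaker datum and $A_\pi$ fixes the Whittaker functional, then $a(\tilde\varphi,\pi)=1$; in particular, this member does occur in the sum.

\subsection{Packets obtained by base change are distinguished}

This is the only place where (H3) is used.

\ass{Lemma}{Let $\varphi$ be discrete with $n(\varphi,1)>0$. Then $m(\Sigma_\varphi,\omega_H)>0$.}

Proof. Let $\pi\in\Pi(\varphi)$ be generic for the datum of Corollary 4.4, and fix $t$ small enough for both parts of that corollary. Matching of orbital integrals extends to singular semisimple elements ([La2], \S2.7), so $I(f)=f'(1)$ in the notation of (H3). Therefore
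$$(1)\qquad I(f*f_t)=\int\sum_{\pi'}a(\tilde\varphi,\pi')\,\tr\big(\pi'(f)\pi'(f_t)A_{\pi'}\big)\,d\mu(\tilde\varphi).$$

A representation with $\pi'(f_t)\ne0$ has vectors fixed by a given compact open subgroup. Such tempered representations lie in finitely many families induced from discrete series. By (H1), their parameters are trivial on a common open subgroup of inertia, and this confines $\tilde\varphi$ to finitely many families. On these families the orders of the component groups and the trace norms of the $\pi'(f_t)$ are bounded. So (1) is an absolutely convergent disintegration, over the unitary dual, of a continuous functional on $C^*(G)$.

By Corollary 4.4(i), the Plancherel decomposition of $\mathcal R$ gives another disintegration of the same functional. The group $G$ is of type I, so the two agree. Consequently, a Borel set on which the operator-valued measure in (1) is non-zero cannot be null for the Plancherel class of $\mathcal R$.

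Let $\mathcal O$ be the set of twists of $\pi$ by the base changes of the unitary unramified characters of $H^{\op}(F)$. Each $\pi'\in\mathcal O$ is generic and satisfies $\pi'(f_t)=\pi(f_t)\ne0$. All its coefficients in (1) are equal to $1$, so there is no cancellation between different $\tilde\varphi$. By hypothesis $\varphi$ has an extension, which is bounded and discrete. The twists of this extension form a set of positive measure, and each of them contributes a member of $\mathcal O$. Hence $\mathcal O$ is not null for $\mathcal R$.

Almost every representation in the decomposition of $\mathcal R$ has a non-zero $(H(F),\omega_H)$-equivariant linear form [Be]. So some member of $\mathcal O$ has one. The twisting characters are trivial on $H(F)$, because the corestriction of their parameters is trivial. Hence $m(\pi,\omega_H)>0$. $\square$

\subsection{The endoscopic terms}

We say that $H$ has property (S) if, for all discrete $\varphi$ and all $u\in Z_{\op}$,
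$${\rm(S)}\qquad m(\Sigma_\varphi,\omega_H\chi_u)=n(\varphi,u).$$
Tori have this property, by the remark at the end of 1.3. By Lemma 1.3(i), it passes to $H$ from a central extension by an induced torus.

\ass{Lemma}{Let $\varphi$ be discrete and $s\in S_\varphi$. Suppose that the groups $H'_\cE$ attached to $(\varphi,s)$, or their extensions used in 3.1, have property (S).

(i) $M(\Sigma_\varphi^s)$ is the number of fixed points of $s$ in $\bar\cX$.

(ii) If $H$ is acyclic, then $c(\Sigma_\varphi^s)\ne0$ if and only if $q(\cY)$ meets $sZ_E$.}

Proof. By (H2), Proposition 3.3 applies with $\Sigma'_\cE=\Sigma_{\varphi'}$, where $\varphi'=\xi_\cE^{-1}\circ\varphi$. The definitions of $\cY$ and $q$ involve only the group structure. So property (S) for $H'_\cE$ says that, for $u'\in Z'_{\op}$,
$$(1)\qquad m(\Sigma'_\cE,\omega_{H'}\chi_{u'})=\big|Z'_F\backslash\{y\in\cY\cap\cE;\ q(y)=u'\}\big|.$$
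When an extension $H_1$ is needed, we use here the proof of Lemma 1.3(i), which applies unchanged to $\cE\subset Z(\hat H_1)\cE$.

Since $|H^1(F,H')|=|Z'_F/Z_F^0|$, Proposition 3.3(i) becomes
$$M(\Sigma_\varphi^s)=r^{-1}\sum_\cE|Z_F^0\backslash(\cX_1\cap\cE)|.$$
An element $y\in\cX_1$ lies in a form if and only if it centralizes an element of $sZ_E$. The form is then unique, being the group generated by $y$ and $\cG'$. This condition on $y$ says exactly that $s$ fixes its class in $\bar\cX$. Each point of $\bar\cX$ has $r$ preimages in $Z_F^0\backslash\cX_1$. This proves (i).

The terms of Proposition 3.3(ii) are non-negative. By (1), their sum is non-zero if and only if there are a form $\cE$ and an element $y\in\cY\cap\cE$ with $q(y)\in s_\cE Z_{\op}$. This implies $q(y)\in sZ_E$. Conversely, suppose that $q(y)\in sZ_E$. Since $y$ commutes with $q(y)$, it normalizes $\cG'$, and $y^2=q(y)\varphi(j^2)$ lies in $\cG'$. So $y$ and $\cG'$ generate a form, for which we can take $s_\cE=q(y)$. $\square$

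\subsection{The stable term}

\ass{Proposition}{Under the conjectures of 5.1, $H$ has property (S).}

Proof. We argue by induction on the number of roots, and we may assume that $H$ is acyclic. Fix $\varphi$, and put
$$\ell=|\bar S_\varphi|,\qquad m_u=m(\Sigma_\varphi,\omega_H\chi_u),\qquad n_u=n(\varphi,u).$$
If $s\ne1$ in $\bar S_\varphi$, then $G'$ has fewer roots than $H$, so Lemma 5.3 applies to $s$.

We first show that
$$(1)\qquad m_u\equiv n_u\pmod\ell.$$
By Lemma 1.3(ii) we may take $u=1$. Since $H$ is acyclic, we have $M=m(\cdot,\omega_H)$ and $\Cor(Z_E)=Z_F$, so $|\bar\cX|=n_1$. By Lemma 5.3(i) and Burnside's formula,
$$M(\pi(\varphi,1))=\ell^{-1}\sum_{s\in\bar S_\varphi}M(\Sigma_\varphi^s)=|\bar S_\varphi\backslash\bar\cX|+\ell^{-1}(m_1-n_1).$$
The left side is an integer, which proves (1).

Next we show that
$$(2)\qquad\sum_{u\in\cA}m_u=\sum_{u\in\cA}n_u.$$
By Proposition 2.3,
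$$\sum_um_u=c(\Sigma_\varphi)=\sum_\lambda\dim\lambda\cdot c(\pi(\varphi,\lambda))\le\sum_\lambda(\dim\lambda)^2=\ell.$$
By this and 1.2(1), both sides of (2) lie between $0$ and $\ell$. They are congruent modulo $\ell$. It remains to exclude the cases where one side is $\ell$ and the other is $0$.

Suppose that $\sum m_u=\ell$. Then every $\lambda$ has dimension $1$ and every member of the packet has sign $+1$. In particular $\cY\ne\emptyset$, by (H1). Also $c(\Sigma_\varphi^s)=\sum_\lambda\lambda(s)=0$ for $s\ne1$. By Lemma 5.3(ii) we have $q(\cY)\subset Z_E$, and so $\sum n_u=\ell$ by 1.2(1).

Suppose that $\sum n_u=\ell$. Then $\cY\ne\emptyset$ and $q(\cY)\subset Z_E$. By Lemma 5.3(ii) we have $c(\Sigma_\varphi^s)=0$ for $s\ne1$, so
$$c(\pi(\varphi,1))=\ell^{-1}\sum_um_u.$$
Since $\cY\neq\emptyset$, the map $\pi\mapsto(\pi^\sigma)^\vee$ preserves the packet. It also preserves genericity for our Whittaker datum, whose character is inverted by $\sigma$. So it fixes $\pi(\varphi,1)$, whose sign is therefore non-zero. Hence $\sum m_u\ne0$. This proves (2).

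If $\cA$ is trivial, the proof is complete. In general, by (2) it suffices to show that $m_u\ge n_u$ for every $u$. By (1), this can fail only if $n_u=\ell$ and $m_u=0$. After twisting as in Lemma 1.3(ii), that is excluded by Lemma 5.2. $\square$

\smallskip
We can now prove the theorem. By the proposition, Lemma 5.3(i) holds for every $s$, including $s=1$. It says that the class function $s\mapsto\sum_\lambda M(\pi(\varphi,\lambda))\tr\lambda(s)$ is the character of $\mathbb C[\bar\cX]$. The theorem follows from 1.2(2). $\square$

\subsection{The group $G_2$}

We prove the corollary. The arguments of 5.3 and 5.4 use only (H1) and (H2) for discrete parameters over $E$ and, when $\cA$ is non-trivial, the conclusion of Lemma 5.2. We check these for each group that occurs.

The group $H=G_2$ is acyclic and has $\cA=1$. Its packets are constructed in [GS]. The identities (H2) are the first main theorem of [T], which also completes the indexing of the packets for $p=3$. The correspondence of [GS] is characterized by properties invariant under field automorphisms, so it is compatible with $\sigma$. Since $-1\in W$, stable characters are invariant under $g\mapsto g^{-1}$, so each packet is stable under contragredients.

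For $s\ne1$, the centralizer of $s$ is $SL(3,\mathbb C)$ or $SO(4,\mathbb C)$. The only form is the product of this centralizer with $W_F$. Hence $H'$ is the projective unitary group $PU(3)$ of $E/F$, or the split group $SO(4)$.

The group $GU(3)$ is an acyclic extension of $PU(3)$, with $\mathbf D={\rm Res}_{E/F}\mathbb G_m$. So $\cA=1$. Over $E$ it becomes $GL(3)\times GL(1)$, for which (H1) is known and $\bar S_\varphi=1$. Hence $PU(3)$ has property (S).

The group $SO(4)$ has the acyclic extension
$$H_1=\{(g_1,g_2)\in GL(2)\times GL(2);\ \det g_1=\det g_2\}.$$
Its packets are obtained by restriction from $GL(2,E)^2$, and they satisfy (H1) and (H2) by [LL] and [HS]. The centralizer of a non-central element of $\hat H_1$ is either a proper Levi subgroup or a finite extension of a torus. So the proper endoscopic groups attached to discrete parameters are tori, which have property (S).

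It remains to prove the conclusion of Lemma 5.2 for $H_1$. An extension of $\varphi$ is a parameter of $H_1^{\op}\subset U(2)^2$, and it lifts to a parameter of $U(2)^2$ by [La1]. The base change of the lift is the parameter of a discrete series $\pi_1\boxtimes\pi_2$ of $GL(2,E)^2$. Each $\pi_i$ is a stable base change from $U(2)$, so it is $(GL(2,F),\eta\circ\det)$-distinguished ([Kab], [AR]). The restriction of $\pi_1\boxtimes\pi_2$ to $H_1(E)$ is a finite sum of members of $\Pi(\varphi)$. One of them therefore has an $H_1(F)$-invariant linear form, and $\omega_{H_1}=1$. Hence $SO(4)$ has property (S), and the corollary follows. $\square$

\smallskip
{\bf Example.} Suppose that $S_\varphi$ is the symmetric group on three letters and that $\Pi(\varphi)$ is stable under $\sigma$. This group has trivial centre and no outer automorphism. So $\cY$ contains a unique element $y_0$ that centralizes $S_\varphi$, and $q(y_0)=1$. Then $\bar\cX=\{sy_0;\ s^2=1\}$. The members of the packet indexed by the trivial representation, the two-dimensional representation and the sign character have spaces of $G_2(F)$-invariant forms of dimensions $2$, $1$ and $0$.

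\bigskip

\noindent{\bf Bibliography}

\medskip

[AP] U. K. Anandavardhanan, D. Prasad: {\it Distinguished representations for $SL(n)$}, Math. Res. Lett. 25 (2018)

[AR] U. K. Anandavardhanan, C. S. Rajan: {\it Distinguished representations, base change, and reducibility for unitary groups}, Int. Math. Res. Not. (2005)

[A] J. Arthur: {\it A note on $L$-packets}, Pure Appl. Math. Q. 2 (2006)

[Be] J. Bernstein: {\it On the support of Plancherel measure}, J. Geom. Phys. 5 (1988)

[B1] R. Beuzart-Plessis: {\it On distinguished square-integrable representations for Galois pairs and a conjecture of Prasad}, Invent. Math. 214 (2018)

[B2] R. Beuzart-Plessis: {\it Plancherel formula for $GL_n(F)\backslash GL_n(E)$ and applications to the Ichino--Ikeda and formal degree conjectures for unitary groups}, Invent. Math. 225 (2021)

[BW] R. Beuzart-Plessis, C. Wan: {\it A local twisted trace formula for Whittaker induction of coregular symmetric pairs: the geometric side}, arXiv:2312.10845

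[CT] J.-L. Colliot-Th\'el\`ene: {\it R\'esolutions flasques des groupes lin\'eaires connexes}, J. reine angew. Math. 618 (2008)

[FLO] B. Feigon, E. Lapid, O. Offen: {\it On representations distinguished by unitary groups}, Publ. Math. IH\'ES 115 (2012)

[GGP] W. T. Gan, B. Gross, D. Prasad: {\it Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups}, Ast\'erisque 346 (2012)

[GS] W. T. Gan, G. Savin: {\it The local Langlands conjecture for $G_2$}, Forum Math. Pi 11 (2023)

[Go] R. Gow: {\it Two multiplicity-free permutation representations of the general linear group $GL(n,q^2)$}, Math. Z. 188 (1984)

[HS] K. Hiraga, H. Saito: {\it On $L$-packets for inner forms of $SL_n$}, Mem. Amer. Math. Soc. 215 (2012)

[Kab] A. Kable: {\it Asai $L$-functions and Jacquet's conjecture}, Amer. J. Math. 126 (2004)

[Kal] T. Kaletha: {\it The local Langlands conjectures for non-quasi-split groups}, in Families of automorphic forms and the trace formula, Springer 2016

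[Kaw] N. Kawanaka: {\it On subfield symmetric spaces over a finite field}, Osaka J. Math. 28 (1991)

[K1] R. Kottwitz: {\it Sign changes in harmonic analysis on reductive groups}, Trans. Amer. Math. Soc. 278 (1983)

[K2] R. Kottwitz: {\it Stable trace formula: elliptic singular terms}, Math. Ann. 275 (1986)

[KS] R. Kottwitz, D. Shelstad: {\it Foundations of twisted endoscopy}, Ast\'erisque 255 (1999)

[La1] J.-P. Labesse: {\it Cohomologie, $L$-groupes et fonctorialit\'e}, Compositio Math. 55 (1985)

[La2] J.-P. Labesse: {\it Cohomologie, stabilisation et changement de base}, Ast\'erisque 257 (1999)

[LL] J.-P. Labesse, R. P. Langlands: {\it $L$-indistinguishability for $SL(2)$}, Canad. J. Math. 31 (1979)

[L] R. P. Langlands: {\it Stable conjugacy: definitions and lemmas}, Canad. J. Math. 31 (1979)

[LS] R. P. Langlands, D. Shelstad: {\it On the definition of transfer factors}, Math. Ann. 278 (1987)

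[Lu] H. Lu: {\it The Prasad conjectures for $GSp_4$ and $PGSp_4$}, arXiv:1802.10336

[Lus] G. Lusztig: {\it $G(F_q)$-invariants in irreducible $G(F_{q^2})$-modules}, Represent. Theory 4 (2000)

[MW] C. M{\oe}glin, J.-L. Waldspurger: {\it Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques}, Math. Z. 196 (1987)

[NV] P. Nelson, A. Venkatesh: {\it The orbit method and analysis of automorphic forms}, Acta Math. 226 (2021)

[P] D. Prasad: {\it A `relative' local Langlands correspondence}, arXiv:1512.04347

[R] F. Rodier: {\it Mod\`ele de Whittaker et caract\`eres de repr\'esentations}, Lecture Notes in Math. 466, Springer 1975

[Sc] D. Schwein: {\it Formal degree of regular supercuspidals}, arXiv:2101.00658

[Sh] F. Shahidi: {\it A proof of Langlands' conjecture on Plancherel measures; complementary series for $p$-adic groups}, Ann. of Math. 132 (1990)

[T] Y. Takanashi: {\it Endoscopic description of the local Langlands correspondence for $G_2$}, arXiv:2609.19439

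[V] S. Varma: {\it On a result of Moeglin and Waldspurger in residual characteristic $2$}, Math. Z. 277 (2014)

[W] J.-L. Waldspurger: {\it La conjecture locale de Gross-Prasad pour les repr\'esentations temp\'er\'ees des groupes sp\'eciaux orthogonaux}, Ast\'erisque 347 (2012)

[Wa] C. Wang: {\it Distinction and quadratic base change for regular supercuspidal representations}, arXiv:2201.00447

\end{document}
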